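\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{obs}[theorem]{Observation}
\newtheorem{hyp}[theorem]{Hypothesis}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{de}[theorem]{Definition}
\newtheorem{ex}[theorem]{Example}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cc}{\mathfrak c}
\newcommand{\bM}{\mathbf M}
\newcommand{\MM}{\mathbb M}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\ind}{\mathrel{\downarrow}}
\newcommand{\sm}{\setminus}

\title{Classification over a predicate -- the Main Gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a Main Gap theorem for countable theories that are stable over a monadic predicate $P$, in the sense that all finite independent systems of models are stable. Either every model is constructible over its $P$-part together with a well-founded tree of small submodels, and there are few models over each $P$-part; or, after adding Cohen subsets, there are $2^\lambda$ models of cardinality $\lambda$ over a single $P$-part. The theory of $P$ itself is arbitrary.
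\end{abstract}

\section{Introduction}

Shelah's Main Gap theorem \cite{Sh90} leaves a countable first order theory two options. It may have the maximal number of models in every uncountable cardinality. If it does not, each of its models is assembled canonically from a well-founded tree of small submodels, and the models can be counted.

Classification over a predicate asks for such a theory when one part of the model is given in advance and may be as complicated as we please.

\begin{de}
Let $T$ be a complete theory with a monadic predicate $P$, and let $T^P$ be the theory of the $P$-part. For $N\models T^P$, let $I(\lambda,N)$ be the number of models $M$ of cardinality $\lambda$ with $P^M=N$, up to isomorphism over $N$.
\end{de}

\begin{ex}
For vector spaces over a field $P$ we have $I(\aleph_\alpha,N)\le|\alpha|+\aleph_0$, whatever the field is. For a map onto $P$ with infinite fibres, the size of each fibre can be chosen separately. Thus $I(\lambda,N)=2^\lambda$ when $|N|=\lambda>\aleph_0$, even if $P$ is a pure set.
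\end{ex}

\underline{Problem}: Is there a Main Gap for the function $I(\lambda,N)$?

\medskip

Pillay and Shelah \cite{PS85} introduced stability over $P$ and showed that one should assume $P$ to be stably embedded. Shelah \cite{Sh86} showed that an unstable model gives many models over $P$ in a forcing extension. He also developed the structure theory for theories without two-cardinal models, where there are no dimensions. The examples of Hart and Shelah \cite{HS90} show that systems of models of every finite dimension have to be considered.

Shelah and Usvyatsov took up the general case. They proved definability of types, amalgamation and generic stability in \cite{SU22}. In \cite{SU25} they showed that if all good systems are stable then every model of $T^P$ is a $P$-part. Existence and primeness under stronger assumptions are studied in \cite{Us24,Us25}, and internal covers in \cite{Pi26,MP26}. To our knowledge, no general classification was available for theories that have dimensions over $P$.

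We answer the Problem for theories stable over $P$. Write $\cc=2^{\aleph_0}$, and $\mathrm{Add}(\kappa,\lambda)$ for the forcing that adds $\lambda$ Cohen subsets to $\kappa$.

\begin{theorem}[The Main Gap over $P$]\label{main}
Let $T$ be countable and stable over $P$ (Hypotheses \ref{h1} and \ref{h2}). Then one of the following holds.
\begin{itemize}
\item[(A)] There is an ordinal $\gamma<(2^\cc)^+$ such that every model $M$ is constructible over $P^M\cup\bigcup_{\eta\in J}M_\eta$, where $(M_\eta)_{\eta\in J}$ is an independent tree of submodels of cardinality at most $\cc$, and $J$ is well-founded of rank at most $\gamma$. Moreover, for all $N$ and $\alpha$,
\[ I(\aleph_\alpha,N)\le |N|^{\cc}+\beth_\gamma(|\alpha|+\aleph_0). \]
\item[(B)] Whenever $\kappa=\kappa^{<\kappa}>\cc$ and $\lambda>\kappa^{+\omega}$ is regular, $\mathrm{Add}(\kappa,\lambda)$ forces that $I(\lambda,N)=2^\lambda$ for some $N$.
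\end{itemize}
More precisely, (A) holds if $T$ is superstable, locally small, without the dimensional order property, and shallow, all over $P$. Otherwise (B) holds.
\end{theorem}

The forcing in (B) preserves cardinals and the four properties just named. For instance, start from GCH and take $\kappa=\aleph_{\omega_3+1}$, $\lambda=\kappa^{+\omega+1}$. In the extension, every countable theory stable over $P$ has either at most $\lambda$ models of cardinality $\lambda$ over each $P$-part, or $2^\lambda$ over one of them.

The theorem has two limitations. First, as in \cite{Sh86}, non-structure is obtained in a forcing extension. For unsuperstable and for deep theories our proofs are in ZFC. Second, stability over $P$ is a hypothesis. Shelah and Usvyatsov conjecture in \cite{SU25} that instability of systems implies non-structure, and we do not address this. Our systems are a variant of their good systems; we do not claim that the two stability hypotheses are equivalent. Ours holds whenever all complete sets are stable. This covers stable theories (after Morleyization), vector spaces over an arbitrary infinite field, and $ACFA_0$ over its fixed field \cite{Us25}.

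The plan of the proof is Shelah's \cite{Sh90}. We also borrow from Harrington and Makkai \cite{HM85} for deep theories, from Shelah and Buechler \cite{SB89} for dominated submodels, and from Lachlan \cite{La72} for local isolation. The induction on cardinality through systems is the one used in \cite{Sh86,SU25}. A related non-elementary Main Gap is that of Grossberg and Hart \cite{GH89} for excellent classes.

Two features have no classical counterpart. The $P$-parts of a system cannot be made symmetrically independent, so we work with ordered arrays. And before decomposing a model we prove that it descends to a small $P$-part (Theorem \ref{descent}).

\medskip

This paper is organized as follows. Section 2 collects the known facts that we use, and Section 3 develops systems and arrays. Sections 4 and 5 treat superstability and the existence of constructible models. Section 6 is about orthogonality and domination, and Section 7 about the dimensional order property. In Section 8 we decompose and count the models. Section 9 deals with deep theories and completes the proof.

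\section{The setting and basic facts}

\begin{hyp}\label{h1}
$T$ is a countable complete relational theory with quantifier elimination, and $P$ is infinite and stably embedded.
\end{hyp}

See \cite{PS85,SU22} for the reasons behind this hypothesis, and \cite{Zh26} for what can happen without it. Sets and models lie in a monster model $\cC$, and $P^A=A\cap P^\cC$. Tuples are finite unless we say otherwise. A notion defined for tuples applies to a set if it applies to all its finite tuples. For a tuple $a$, we write $a\in K\sm M$ if $a$ lies in $K$ but not entirely in $M$. We write $M\prec_PK$ if $M\prec K$ and $P^M=P^K$.

\begin{de}
\begin{enumerate}
\item $A$ is \emph{complete} if each formula over $A$ with a solution in $P^\cC$ has one in $P^A$. For such $A$, $S_*(A)$ consists of the \emph{$*$-types}: the types $\tp(c/A)$ with $Ac$ complete and $P^{Ac}=P^A$.
\item A complete set $A$ is \emph{stable} if $|S_*(A')|\le|A'|^{\aleph_0}$ for all $A'\equiv A$.
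\item $A\subseteq_tB$ if $A\subseteq B$ and $\tp(B/A)$ is finitely satisfiable in $A$.
\item $p\in S(A)$ is \emph{locally isolated} if for each $\varphi(x,y)$ some formula of $p$ decides every $\varphi(x,a)$ with $a\in A$. A set is \emph{locally atomic} over $A$ if its tuples have locally isolated types over $A$.
\end{enumerate}
\end{de}

We assume throughout that models are stable; this is part of Hypothesis \ref{h2}.

\begin{fact}\label{facts}
Let $A$ be stable.
\begin{enumerate}
\item \emph{(\cite[6.3, 7.1]{Us25}, \cite[\S4]{SU25})} Every consistent formula over $A$ belongs to a locally isolated type over $A$. Locally isolated types over complete sets are $*$-types. If $\tp(c/A)\in S_*(A)$, then $Ac$ is stable.
\item \emph{(\cite[7.2, 8.5]{SU22})} Let $p\in S_*(A)$. For each $\varphi(x,y)$ there is a formula $d_p\varphi(y)$ over $A$ such that $\varphi(x,a)\in p$ iff $\cC\models d_p\varphi(a)$, for $a\in A$. If $A\subseteq_tB$, these formulas define a type $p|B\in S(B)$, the \emph{stationarization} of $p$. It is a $*$-type if $B$ is complete.
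\item \emph{(\cite[6.4, 6.5]{SU22})} If $A$ is saturated of cardinality $\mu=\mu^{<\mu}>\aleph_0$, then every $\mu$-saturated model containing $A$ has a $\mu$-saturated submodel that contains $A$ and is $\mu$-atomic over $A$.
\item \emph{(\cite[9.12--9.14]{SU22})} If $M$ is a model and $p\in S_*(M)$, then $p|\cC$ is generically stable. So it is finitely satisfiable in $M$ and is the only global non-forking extension of $p$. Its Morley sequences are indiscernible sets, and each of its formulas holds of all but finitely many members of such a sequence.
\end{enumerate}
\end{fact}

In \cite{SU22} it is assumed for convenience that there are arbitrarily large $\mu=\mu^{<\mu}$. Stability then amounts to the finiteness of certain ranks \cite[\S5]{SU22}. That condition is absolute, and in the absence of such cardinals we take it as the definition. So a statement about given sets may be checked after a sufficiently closed collapse.

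In (ii), a realization $c$ of $p$ realizes $p|B$ iff $\tp(B/Ac)$ is finitely satisfiable in $A$. We then write $c\ind_AB$.

We identify a $*$-type over a model with its global extension. Being a $*$-type is a first order property of the defining formulas. Hence (iv) applies over every model over which $p$ is definable. We call a countable such model a \emph{base} of $p$. The notation $a\models p|X$ presupposes that $X$ contains a base. Since $*$-types are both definable and finitely satisfiable, they \emph{commute}:
\[ a\models p|X \text{ and } b\models q|Xa \iff b\models q|X \text{ and } a\models p|Xb. \]
So independence over models is symmetric and transitive for realizations of $*$-types.

\begin{lem}\label{basic}
\begin{enumerate}
\item If $C$ is locally atomic over $A$ and $D$ over $AC$, then $CD$ is locally atomic over $A$.
\item Let $A\subseteq_tB$ and let $C$ be locally atomic over $A$. Then $C$ is locally atomic over $B$, by the same formulas. A formula over $AC$ true of $b\in B$ follows from a formula over $A$ true of $b$; so $AC\subseteq_tBC$. A construction over $A$ is a construction over $B$.
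\item Over a countable stable set there is a countable locally atomic model. It can be chosen to realize a given locally isolated type.
\item Let $p$ be a global $*$-type. If $a\models p|X$ and $C$ is locally atomic over $X$, then $a\models p|XC$. If $a\models p|M$ for a model $M$, then $a\models p|(M\cup P^\cC)$.
\item If $p\in S_*(M)$ is finitely satisfiable in $C\prec M$, then it is definable over $C$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $\theta(x,c)\in\tp(d/AC)$ decide the formulas $\varphi(x,c,a)$, $a\in A$. Conjoin $\theta(x,w)$ with a formula of $\tp(c/A)$ deciding all $\forall x(\theta(x,w)\to\pm\varphi(x,w,a))$.

(ii) The statement ``$\theta(x)$ does not decide $\varphi(x,y)$'' is a formula in $y$ over $A$. If it has no solution in $A$, it has none in $B$. For the second assertion use $\forall x(\theta(x)\to\varphi(x,y))$. The rest follows.

(iii) Iterate Fact \ref{facts}(i) and use (i).

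(iv) We have $X\subseteq_tXa$. So $\tp(C/X)\vdash\tp(C/Xa)$, and hence $\tp(a/X)\vdash\tp(a/XC)$. For the second assertion, $\tp(a/M)$ contains formulas defining $\tp(Ma/P^\cC)$ over $P^M$.

(v) For $\psi(x,y)$ over $C$, the type $p$ contains a formula $\forall y\in P\,(\psi(x,y)\leftrightarrow\chi(y))$ with $\chi$ over $P^M$. This formula has a solution in $C$, so $\chi$ is equivalent on $P$ to a formula over $C$. Thus $p{\restriction}C\in S_*(C)$. Now $p$ extends to a global coheir of $p{\restriction}C$, and Fact \ref{facts}(iv) applies.
\end{proof}

We use the standard properties of constructible models \cite[Ch.~IV]{Sh90}. A model constructible over $A$ is atomic and prime over $A$, and it is unique over $A$ (Ressayre). It is constructible over $Ab$ for each of its tuples $b$. It is also constructible over $AX$ whenever $X$ is closed under taking the parameters of the isolating formulas in a construction.

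\section{Systems and arrays}

\begin{de}
A \emph{system} is a complete set $A=P^A\cup M_1\cup\dots\cup M_n$, with marked models $M_k$, that has the following property for each $k$. If a formula over $M_k$ holds of a tuple $(a_l)$ from $A$, then it holds of a tuple $(a'_l)$ from $M_k$ such that $a_l\in M_j$ implies $a'_l\in M_j$ for all $j>k$.
\end{de}

\begin{hyp}\label{h2}
$T$ is \emph{stable over $P$}, that is, every system is stable.
\end{hyp}

\begin{obs}\label{sys}
The class of systems is elementary, with predicates for the marked models. Let $A$ be a system and $B$ a model with $A\cup B$ complete. Suppose that every formula over $B$ true of a tuple from $A$ is true of a tuple from $B$ whose entries stay in the same marked models. Then $A\cup B$ is a system, with $B$ listed first.
\end{obs}

\begin{proof}
The first claim follows from quantifier elimination. In the second, the condition for $B$ is the assumption. For the other marked models, quantify existentially over the entries outside $A$.
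\end{proof}

\begin{lem}\label{swap}
Let $D$ be stable and $M\supseteq D$ a model with $P^M=P^D$. Let $E\supseteq D$, with $\tp(E/M)$ finitely satisfiable in $D$.
\begin{enumerate}
\item If $\models\varphi(d,e)$ with $d\in M$ and $e\in E$, then some consistent formula over $D$ implies $\varphi(x,e)$.
\item If $D\subseteq E'\subseteq E$, $c\in E$ and $\tp(c/E')$ is locally isolated, then $\tp(c/E'M)$ is locally isolated by formulas over $E'$.
\end{enumerate}
\end{lem}

\begin{proof}
We may pass to an elementary extension of the whole configuration that is saturated of cardinality $\mu=\mu^{<\mu}>\aleph_0$.

We claim that for $d\in M$ and countable $C\subseteq E$ there is $d'\equiv_Cd$ whose type over $D$ is locally isolated. Take $B\prec M$ as in Fact \ref{facts}(iii). Since $D$ is saturated, $B$ is locally atomic over $D$. Let $r=\tp(d/B)\in S_*(B)$. As $\tp(E/M)$ is finitely satisfiable in $B$, we have $d\models r|BE$. The model $B$ contains a Morley sequence in $r$ of length $\omega_1$ over a base. All but countably many of its members will do for $d'$.

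Clause (i) follows from the claim and Lemma \ref{basic}(ii).

For (ii), let $q\subseteq\tp(c/E')$ be a countable set of formulas witnessing local isolation, with parameters $C$. Given $e\in E'$ and $d\in M$, take $d'\equiv_{Ce}d$ as in the claim. Since $D\subseteq_t E$, we have $\tp(d'/E')\vdash\tp(d'/E'c)$. So $q\vdash\tp(c/E'd')$. Hence $q$ decides $\varphi(x,e,d')$, and therefore $\varphi(x,e,d)$. By saturation, a finite part of $q$ decides all these formulas.
\end{proof}

We now describe the index sets for our constructions. Let $I$ be well-ordered. Some elements $\delta\in I$, called \emph{tags}, come with a countable set $L_\delta$ of smaller elements that are not tags. A set $z\subseteq I$ is \emph{closed} if $\delta\in z$ implies $L_\delta\subseteq z$. Let $\cF$ be the family of closures of finite sets. The \emph{generators} of $u\in\cF$ are its finitely many elements that lie in no $L_\delta$ with $\delta\in u$.

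For distinct $u,v\in\cF$, the set $u\triangle v$ has a largest element, which is a generator of $u$ or of $v$. Put $v<u$ if it lies in $u$. This is the antilexicographic order on the sets of generators, so it is a well-order. It extends inclusion. For closed $z$, let
\[ \pi_z(v)=\{l\in z: l\in v,\text{ or } l<k \text{ for some } k\in v\sm z\}. \]
This is a closed set, increasing with $v$, and each of its subsets in $\cF$ is $\le v$. For a family $(A_u)_{u\in\cF}$ and closed $z$, put $A_z=\bigcup_{u\subseteq z}A_u$.

\begin{de}
An \emph{array} is an increasing family $(A_u)_{u\in\cF}$ of countable sets such that $A_I$ is complete and the following holds.
\begin{itemize}
\item[$(*)$] If $z$ is closed, $a_i\in A_{v_i}$ and $\models\varphi(a_1,\dots,a_m)$, then $\models\varphi(a_1',\dots,a_m')$ for some $a_i'\in A_{\pi_z(v_i)}$, with $a_i'=a_i$ whenever $v_i\subseteq z$.
\end{itemize}
Let $(M_v)$ be an increasing family of countable models, indexed by a subfamily of $\cF$ that is closed under subsets in $\cF$. Put
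\[ \partial_u=A_u\cup\bigcup_{v\subsetneq u}M_v,\qquad E_u=A_I\cup\bigcup_{v<u}M_v. \]
The family is \emph{free} if, for each of its indices $u$, the set $\partial_u$ is stable, $\partial_u\subseteq M_u$, $P^{M_u}=P^{A_u}$, and $\tp(E_u/M_u)$ is finitely satisfiable in $\partial_u$.
\end{de}

Stationarizations are unique. So, by induction along $<$, a coherent family of isomorphisms $M_u\to M'_u$ over $A_u$ between two free families has a union that is elementary over $A_I$. We refer to this as the \emph{uniqueness} of free families.

\begin{lem}[The Array Lemma]\label{array}
Let $u\in\cF$ and let $(M_v)_{v<u}$ be free.
\begin{enumerate}
\item $(*)$ remains true if some $a_i$ are taken in $M_{v_i}$ with $v_i<u$, the corresponding $a_i'$ being found in $M_{\pi_z(v_i)}$.
\item $\partial_u\subseteq_tE_u$, and both sets are complete. If $k_1<\dots<k_n$ are the generators of $u$, then $P^{A_u}\cup M_{u\sm k_1}\cup\dots\cup M_{u\sm k_n}$ is a system.
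\end{enumerate}
Consequently, if $\partial_u$ is stable, then any countable model containing $\partial_u$ with the same $P$-part has a copy over $\partial_u$ that extends the free family.
\end{lem}

\begin{proof}
(i) We use induction on the largest $v$ for which a tuple from $M_v$ occurs. Write the formula as $\varphi(b,e)$, with $b\in M_v$ and $e\in E_v$.

Suppose $v\subseteq z$. On $E_v$, the formula $\varphi(b,y)$ is equivalent to a formula $\chi(y,d)$ with $d\in\partial_v$. Apply the induction hypothesis to $\chi(e,d)$. It fixes $d$ and keeps $e$ inside $E_v$, so we may keep $b$.

Suppose $v\not\subseteq z$. Lemma \ref{swap}(i) gives $\theta(x,d)$, with $d\in\partial_v$, such that
\[ \models\exists x\,\theta(x,d)\wedge\forall x(\theta(x,d)\to\varphi(x,e)). \]
The induction hypothesis gives $d',e'$ satisfying this formula, with $d'$ in the model $M_{\pi_z(v)}$. Let $b'$ be a solution of $\theta(x,d')$ in that model.

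(ii) If $v<u$, then $\pi_u(v)$ omits the generator $\max(u\triangle v)$ of $u$. So (i) with $z=u$ gives $\partial_u\subseteq_tE_u$. The set $E_u$ is complete by Fact \ref{facts}(ii) and induction. Hence so is $\partial_u$, and so is every set between $P^{A_u}$ and $\partial_u$.

For the system condition at $k_i$, use $z=u\sm k_i$. If $j>i$ and $v\subseteq u\sm k_j$, then $k_j\notin\pi_z(v)$. An entry lying in several marked models is listed several times, and the equalities are added to the formula.
\end{proof}

\section{Superstability and rank}

\begin{de}
A type $p\in S_*(M)$ is \emph{anchored} at $b\in M$ if each of its formulas over $M$ has a solution in every model containing $b$. $T$ is \emph{superstable over $P$} if every $*$-type over a model is anchored at some tuple.
\end{de}

A $*$-type over $M$ that is definable over $\mathrm{acl}^{eq}(b)$ is anchored at $b$. By Lemma \ref{basic}(v), a type anchored at $b$ is definable over every submodel of $M$ containing $b$.

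\begin{lem}\label{rank}
Let $T$ be superstable over $P$. There is an automorphism invariant ordinal rank $\rho$ on the pairs $(M,p)$, $p\in S_*(M)$, with the following property. Each $p\in S_*(M)$ contains a \emph{special} formula $\varphi(x,b)$: whenever $b'\equiv b$ and $\varphi(x,b')\in q\in S_*(M')$, either $\rho(q)<\rho(p)$, or $\rho(q)=\rho(p)$ and $q$ is anchored at $b'$.
\end{lem}

\begin{proof}
Let $\mathcal K_0$ consist of all the pairs. Obtain $\mathcal K_{\alpha+1}$ by deleting those that contain a formula $\varphi(x,b)$ such that every member of $\mathcal K_\alpha$ containing $\varphi(x,b)$ is anchored at $b$. Take intersections at limits. It suffices to show that the eventual value $\mathcal K$ is empty.

Suppose not. We build increasing tuples $b_n$ and stronger and stronger formulas $\varphi_n(x,b_n)$, each belonging to a member of $\mathcal K$. Given $\varphi_n$, take $(M',q)\in\mathcal K$ containing it and not anchored at $b_n$. Conjoin to $\varphi_n$ a formula of $q$ that has no solution in some model containing $b_n$.

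Using $q$ and $M'$, also attend to one task from a bookkeeping list. The tasks are: to decide a formula over $b_n$; to add $\exists y\in P\,\psi(x,y)\to\psi(x,e)$, with $e\in P^{M'}$, for a formula $\psi$ over $b_n$; and to put into $b_{n+1}$ a solution of a consistent formula over $b_n$.

In the end $\bigcup b_n$ is a model. The $\varphi_n$ generate a $*$-type over it that is not anchored at any tuple.
\end{proof}

\begin{theorem}\label{unss}
If $T$ is not superstable over $P$, then for every regular $\lambda>\aleph_0$ there is $N$ with $I(\lambda,N)=2^\lambda$.
\end{theorem}

\begin{proof}
There are a countable model $B$ and $p\in S_*(B)$ that is definable over no $\mathrm{acl}^{eq}(b)$ with $b\in B$. Write $B=\bigcup b_n$, with $b_0=\emptyset$, so that some canonical parameter $e_n$ of a formula $d_p\varphi$ lies in $\mathrm{dcl}^{eq}(b_n)\sm\mathrm{acl}^{eq}(b_{n-1})$.

Build an infinitely branching tree of conjugates of $(b_n)$ in which the copies of $e_n$ at siblings are distinct. Add function symbols $\tau_n$ enumerating this tree along an infinite sequence in $P$, and Skolemize. Ramsey's theorem and compactness give indiscernibles $t_i\in P$, of any order type, with two properties. First, $(\tau_n(t_{i_1},\dots,t_{i_n}))_n\equiv(b_n)_n$ whenever $i_1<i_2<\cdots$. Second, the corresponding copy of $e_n$ changes if $i_n$ alone is changed.

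Let $I_0$ be the set of successor ordinals below $\lambda$. Index the indiscernibles by an initial block followed by one block for each $l\in I_0$, all blocks having order type $\omega$. Let $H_u$ be the Skolem hull of the initial block and the blocks in $u$. Put $H=H_{I_0}$ and $N=P^H$.

Let $S\subseteq\lambda$ be a set of ordinals of cofinality $\omega$, and $I=I_0\cup S$. Make each $\delta\in S$ a tag, with $L_\delta\subseteq I_0$ cofinal in $\delta$ of order type $\omega$. The first points of the blocks in $L_\delta$ determine a copy $p_\delta$ of $p$ with a base in $H_{L_\delta}$. Choose $c_\delta\models p_\delta|H$, independent over $H$, and let $A_u=H_u\cup\{c_\delta:\delta\in u\}$.

We check that this is an array. The set $A_I$ is complete, with $P$-part $N$. For $(*)$, first replace each $c_\delta$ with $\delta\notin z$ by a tuple from $H_{L_\delta}$, using finite satisfiability. Then eliminate the other $c_\delta$ by their defining formulas. Finitely many indiscernibles are now involved. Move those in blocks outside $z$, preserving order, to the tail of the nearest earlier block that is involved and lies in $z$, or else to the tail of the initial block.

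By Lemma \ref{array} there is a free family with each $M_u$ locally atomic over $\partial_u$. Indeed, $\partial_u$ is $H_u$ if $u$ has no tag, it is $H_uc_\delta$ if $u$ is generated by one tag, and it is a system otherwise. Let $M^S=M_I$, whose $P$-part is $N$. Write $M^\alpha$, $A^\alpha$, $H^\alpha$ for the parts indexed by $I\cap\alpha$. Then $(M^\alpha)$ is a filtration of $M^S$, and $M^\alpha$ is locally atomic over $A^\alpha\subseteq_tA_I$.

We claim that a limit $\delta$ lies in $S$ iff some $c\in M^S$ realizes a $*$-type over $M^\delta$ that is definable over no $M^\alpha$ with $\alpha<\delta$.

Let $\delta\in S$. Then $c_\delta\models p_\delta|M^\delta$ by Lemma \ref{basic}(iv). By Lemma \ref{basic}(ii) and the definability of the $p_\gamma$, $\tp(H/M^\alpha)$ is finitely satisfiable in $H^\alpha$. So if $p_\delta$ were definable over $M^\alpha$, its canonical parameters would lie in $\mathrm{dcl}^{eq}(H^\alpha)$. This fails for the copy of $e_n$ as soon as the $n$th element of $L_\delta$ exceeds $\alpha$.

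Let $\delta\notin S$ and $c\in M_u$. Then $u\cap\delta\subseteq\alpha$ for some $\alpha<\delta$. Lemma \ref{array}(i), with $z=(I\cap\alpha)\cup u$, shows that $\tp(M^\delta/M^\alpha c)$ is finitely satisfiable in $M^\alpha$. If $\tp(c/M^\delta)$ is a $*$-type, it follows that $\tp(c/M^\alpha)$ is one too, and that $c\ind_{M^\alpha}M^\delta$.

So $M^S$ determines $S$ modulo the club filter, and we get $2^\lambda$ models.
\end{proof}

\section{Local smallness and constructible models}

\begin{de}\label{good}
The \emph{good} sets are generated by the following clauses. All sets mentioned in building a good set are named by predicates.
\begin{enumerate}
\item $M\cup N$ is good if $M$ is a model and $P^M\prec N\prec P^\cC$.
\item $M_1\cup M_2$ is good if $M_0\prec M_1$, $M_0\prec_PM_2$ and $M_2\ind_{M_0}M_1$.
\item $A_1\cup B$ is good if $A_1$ is good, $A_0\prec A_1$, and $B\supseteq A_0$ is a model locally atomic over $A_0$.
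\end{enumerate}
$T$ is \emph{locally small over $P$} if there are only countably many locally isolated types over each countable good set.
\end{de}

Elementary substructures of good sets are good. Good sets are systems, by Observation \ref{sys} and Lemma \ref{basic}(ii). Local smallness plays the part of the classical NOTOP; compare \cite{LU25}.

\begin{theorem}\label{constr}
If $T$ is locally small over $P$, then there is a constructible model over every good set $A$.
\end{theorem}

\begin{proof}
Let $A$ be countable. Suppose that some consistent formula lies in no isolated type. By alternately splitting and applying Fact \ref{facts}(i), we get $2^{\aleph_0}$ locally isolated types. So the isolated types are dense, and there is a constructible model.

If $A$ is uncountable, write it as a continuous chain of smaller $A_\alpha\prec A$. By induction on cardinality, choose $B_0$ constructible over $A_0$, and $B_{\alpha+1}$ constructible over the good set $A_{\alpha+1}\cup B_\alpha$. Take unions at limits. By Lemma \ref{basic}(ii), these constructions concatenate to a construction of $B_\alpha$ over $A_\alpha$, and finally to one over $A$.
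\end{proof}

The rest of this section proves non-structure when local smallness fails. Fix $\kappa$ and $\lambda$ as in Theorem \ref{main}(B). A \emph{face} of $s\in\lambda^m$ is its restriction to $m-1$ of the coordinates.

\begin{lem}\label{force}
Let $N\models T^P$ and $m\ge1$, and assign a countable set $F_t$ to each face $t$. For $s\in\lambda^m$, let $\Phi_s$ be a property of a model $M$ with $P$-part $N$, together with maps $F_t\to M$ for the faces $t$ of $s$. Assume that $\Phi_s$ is invariant under isomorphisms over $N$ and quantifies only over countable subsets of $M$.

Suppose that the following holds in every forcing extension with no new countable sequences. For each $R\subseteq\lambda^m$ there are a model of cardinality $\lambda$ with $P$-part $N$, and maps of all the $F_t$ into it, such that $\Phi_s$ holds iff $s\in R$.

Then $\mathrm{Add}(\kappa,\lambda)$ forces $I(\lambda,N)=2^\lambda$.
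\end{lem}

\begin{proof}
The forcing is $\kappa$-closed and $\kappa^+$-c.c., and it does not change $2^\lambda$. View it as adding a generic set $G\subseteq\lambda^m$. Split $\lambda$ into sets $\Lambda_\xi$ $(\xi<\lambda)$ of cardinality $\lambda$. For $X\subseteq\lambda$ in $V$, let $R_X=G\cap\bigcup_{\xi\in X}\Lambda_\xi^m$. Choose in $V[R_X]$ a model $M_X$ for $R_X$.

Suppose that a condition $q$ forces $\dot f$ to be an isomorphism $M_X\to M_Y$ over $N$, and let $\xi\in X\sm Y$. The composite $F_t\to M_X\to M_Y$ has a name that uses a set $Z_t\supseteq\mathrm{dom}(q)$ of at most $\kappa$ coordinates.

We use Kuratowski's theorem \cite{Ku51}: if $|\Lambda|\ge\kappa^{+m}$, then $\Lambda^m$ is not a union of $m$ sets of which the $k$th meets each line in direction $k$ in at most $\kappa$ points. So there is $s\in\Lambda_\xi^m$ with $s\notin Z_t$ for every face $t$ of $s$.

Changing $G$ at $s$ preserves $q$, the model $M_Y$, and the maps $F_t\to M_Y$ for these faces. But it reverses the truth value of $\Phi_s$ in $M_X$, and hence in $M_Y$. This is a contradiction.
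\end{proof}

Fix a nonprincipal ultrafilter $U$ on $\omega$. For a structure $W$ and a finite linear order $t$, let $W_t$ be the iterated ultrapower with index set $\omega^t$, the least coordinate being outermost.

We will use the following \emph{substitution} property. Suppose a formula holds almost everywhere on $\omega^t$, and $z\subseteq t$. Then each coordinate $k\notin z$ can be replaced by a function of the coordinates in $z$ below $k$, so that the formula holds almost everywhere on $\omega^z$. To see this, choose the values in increasing order of $k$. In particular, $(W_t)$ satisfies $(*)$, with no tags.

A \emph{template} is a choice of countable models $H_t\prec W_t$ that is compatible with all order embeddings and satisfies $(*)$. By a closure argument, any countably many elements of the $W_t$ lie in a template. We write $N_t=P^{H_t}$, and arrange that $N_t\ne N_\emptyset$ for $t\ne\emptyset$.

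\begin{lem}\label{enlarge}
If $T$ is not locally small over $P$, then for some template and some finite $s\neq\emptyset$ there are uncountably many locally isolated types over $N_s\cup\bigcup_{k\in s}H_{s\sm k}$.
\end{lem}

\begin{proof}
Let $A$ be a countable counterexample, and unfold Definition \ref{good}. We get $A=A^0_0$ and, for $1\le j\le n$,
\[ A_0^{j-1}=A_1^j\cup B^j,\qquad A_0^j\prec A_1^j,\qquad B^j\ind_{A_0^j}A_1^j. \]
Here $B^j$ is a model containing the system $A_0^j$ and having the same $P$-part, and $A_0^n=P^{B^n}$. (In clause (ii) we regard $M_0$ as $P^{M_0}\cup M_0$.) For $j<n-1$, the model $B^j$ is locally atomic over $A_0^j$.

For a system $X$ inside a model $W$ with the same $P$-part, put
\[ \nabla(W,X)=(W^U,X^U\cup W). \]
This is again such a pair, by Observation \ref{sys}. Let $F_j$ be the second component of $\nabla^j(B^j,A_0^j)$.

Embed each $A_1^j$ elementarily in $(A_0^j)^U$ over $A_0^j$. By uniqueness of stationarizations, this map is elementary over $B^j$. By definability, $A_0^{j-1}\subseteq_t(A_0^j)^U\cup B^j$. In particular $A\subseteq_tF_1$. For $j>1$, extend the map to an embedding of $B^{j-1}$ in the $\aleph_1$-saturated model $(B^j)^U$. Then $F_1\subseteq\dots\subseteq F_n$.

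Let $c\in(B^1)^U$ realize a locally isolated type over $A$. We show by induction on $j$ that $\tp(c/F_j)$ is locally isolated and follows from $\tp(c/A)$. This is clear for $j=1$. For the step from $j$ to $j+1$, put
\[ (W,X)=(B^j,A_0^j),\quad (W',X')=\nabla(B^{j+1},A_0^{j+1}),\quad s=\{1,\dots,j\}. \]
Thus $F_j=X_s\cup\bigcup_kW_{s\sm k}$ and $F_{j+1}=X'_s\cup\bigcup_kW'_{s\sm k}$, and $c\in W_s$.

A formula over $W$ that holds of a tuple from $(A_0^{j+1})^U$ holds of a tuple from $A_1^{j+1}$ in the same marked models. If $j=n-1$, this is the completeness of $W$. Otherwise, Lemma \ref{basic}(ii) reduces to a formula over $X$, definability reduces to one over $A_1^{j+1}$, and elementarity applies. Therefore $X'\cup W$ is a system. Also $F_j\subseteq_tF_j\cup X'_s$, by \L o\'s's theorem.

Now adjoin the models $W'_{s\sm k}$ for $k=j,\dots,1$. At stage $k$, the set
\[ D=(X'\cup W)_{s\sm k}\cup\bigcup_{l>k}W'_{s\sm\{k,l\}} \]
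is already present. It is an iterated ultrapower of the second component of $\nabla^{j-k}(W',X'\cup W)$, so it is stable. Substitution for the coordinate $k$ shows that everything present, together with $c$, is finitely satisfiable in $D$ over $W'_{s\sm k}$. Lemma \ref{swap}(ii) completes the step.

So $\tp(c/F_n)$ is locally isolated by formulas over $A$. Take $s=\{1,\dots,n\}$ and a template for $B^n$ that contains $A$.
\end{proof}

\begin{theorem}\label{otop}
If $T$ is superstable but not locally small over $P$, then Theorem \ref{main}(B) holds.
\end{theorem}

\begin{proof}
Fix a template and $n=|s|$ as in Lemma \ref{enlarge}.

A \emph{diagram} $\bM$ is indexed by a family of finite subsets of a linear order, closed under subsets. It consists of countable models $M_u$ with $P$-parts $N_u$, and coherent elementary embeddings extending those between the $N_u$. We require that $(M_v)_{v\subseteq u}$, viewed inside $M_u$, be free over the array $(N_v)_{v\subseteq u}$. We also require that $M_u=H_u$ if $|u|<n$, and that $M_u$ be locally atomic over $\partial_u$ if $|u|\ge n$.

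Every diagram extends to all finite subsets of the order. Indeed, let $u$ be a minimal missing set, with $|u|\ge n$. By Lemma \ref{array} and uniqueness, the $M_v$ with $v\subsetneq u$ can be placed in $\cC$ as a free family, in just one way. Then $\partial_u$ is a system, and any countable locally atomic model over it can serve as $M_u$.

For $e\subseteq u$ with $|e|\ge n$, put
\[ F_e(u)=N_u\cup\bigcup_{k\in e}M_{u\sm k}. \]
Say that two diagrams \emph{agree off $e$} if they agree on all sets not containing $e$. By uniqueness, they then have the same $F_e(u)$.

\medskip
\emph{Claim 1. $M_u$ is locally atomic over $F_e(u)$.}

Let $e\subseteq v\subseteq u$. Then $M_v$ is locally atomic over $E_v$. Adjoin, in increasing order, the $M_{v'}$ with $v'>v$ and $e\not\subseteq v'$. By Lemma \ref{swap}(ii) with $D=\partial_{v'}$, the model $M_v$ stays locally atomic. So it is locally atomic over $F_e(u)\cup E_v$. Now use Lemma \ref{basic}(i).

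\medskip
A \emph{switch} is a quadruple $(\bM,w,e,p)$ with the following properties.
\begin{itemize}
\item $\bM$ is a diagram on all finite subsets of $\mathbb Q$, and $e\subseteq w\subseteq\mathbb Q$ are finite with $|e|\ge n$.
\item $p\in S(F_e(w))$ is omitted in every model of $\bM$.
\item $p$ is realized in $M'_w$ for some diagram $\bM'$ agreeing with $\bM$ off $e$.
\end{itemize}
There is a switch with $w=e$ of size $n$. For any $\bM$ realizes only countably many types over $\partial_w$, whereas every locally isolated type is realized in some choice of $M'_w$.

A switch $(\bM^1,w^1,e^1,p^1)$ is a \emph{successor} of $(\bM,w,e,p)$ if $\bM^1$ and $\bM$ agree on the subsets of $w$, and $w\subseteq w^1$, $e^1\not\subseteq w$, $p\subseteq p^1$. In this case $M_w\subseteq F_{e^1}(w^1)$. By Claim 1, $p^1$ is locally isolated. Since it is omitted, it contains a formula with no solution in $M_w$.

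An infinite sequence of successors would therefore give a $*$-type over the union of a chain of models that is not anchored at any tuple. So we can fix a switch $(\bM,w,e,p)$ with no successor, and a corresponding $\bM'$.

\medskip
\emph{Claim 2. Every diagram that agrees with $\bM$ on the subsets of $w$ omits $p$.}

Let $\bM^1$ be such a diagram on $\mathbb Q$ that omits $p$. Let $\bM^2$ agree with $\bM^1$ off some $e^1\not\subseteq w$. If $c\in M^2_{w^1}$ realized $p$, where $w^1\supseteq w\cup e^1$, then $(\bM^1,w^1,e^1,\tp(c/F_{e^1}(w^1)))$ would be a successor. So $\bM^2$ omits $p$ too.

Now take any diagram as in the claim, and a finite $u\supseteq w$. We may assume $u\subseteq\mathbb Q$. List the sets $e^1\subseteq u$ with $e^1\not\subseteq w$ and $|e^1|\ge n$ in order of size. Starting with $\bM$, treat each $e^1$ in turn: discard the models indexed by supersets of $e^1$, install the given diagram's model at $e^1$, and extend again. Earlier steps are not disturbed, and $p$ stays omitted. In the end we agree with the given diagram on $u$. This proves the claim.

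\medskip
Finally, form a linear order $I$ from $w$ by replacing each point of $e$ with a copy of $\lambda$. Let $N$ be the direct limit of the $N_u$, $u\subseteq I$. Each $s\in\lambda^{e}$ picks out a copy $w_s$ of $w$ in $I$.

Given $R\subseteq\lambda^e$, put on the subsets of $w_s$ a copy of $\bM'$ if $s\in R$, and a copy of $\bM$ otherwise. These choices are compatible, since $\bM$ and $\bM'$ agree off $e$. Extend to a diagram on $I$ and take the direct limit. This model has cardinality $\lambda$ and $P$-part $N$. By Claim 2, it realizes the copy of $p$ at $w_s$ iff $s\in R$. Apply Lemma \ref{force}, with the models $M_{w\sm k}$ $(k\in e)$ as the sets $F_t$.
\end{proof}

\section{Orthogonality and domination}

\begin{hyp}\label{h3}
Until the final proof of Theorem \ref{main}, $T$ is superstable and locally small over $P$.
\end{hyp}

Write $M[N]$ for a constructible model over $M\cup N$. If the models $M_i\succ_PM_0$ are independent over $M_0$, then there is a constructible model over their union. We call it their \emph{sum} $\bigoplus_{M_0}M_i$. To obtain it, add the $M_i$ one at a time, using Theorem \ref{constr} and Lemma \ref{basic}(ii),(iv). The sum of the empty family is $M_0$.

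Write $M\prec_1K$ if $M\prec K$, and for all countable $C\subseteq M$ and countable tuples $c$ in $K$ there is $c'\equiv_Cc$ in $M$. Every subset of $K$ of cardinality at most $\cc$ lies in some $M\prec_1K$ of cardinality at most $\cc$.

\begin{lem}\label{rich}
If $M_0\prec_1M_i$ for all $i$, then $M_i\prec_1\bigoplus_{M_0}M_j$. If $P^M\prec_1N$, then $M\prec_1M[N]$.
\end{lem}

\begin{proof}
Let $c$ be a countable tuple in the sum and let $C\subseteq M_i$ be countable. After enlarging $C$, the tuple $c$ is atomic over $Cd$, where $d$ consists of countably many countable tuples $d_j\subseteq M_j$ with $j\ne i$.

Choose a base $C_0\prec M_0$ for the types of $C$ and of the $d_j$ over $M_0$. Realize the $\tp(d_j/M_0)$ successively in $M_0$, over $C_0$ and the earlier choices. The resulting tuple $d'$ satisfies $d'\equiv_{C_0}d$, and so $d'\equiv_Cd$. The copy of $\tp(c/Cd)$ over $Cd'$ is countable and atomic, so it is realized in $M_i$.

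The second assertion is proved in the same way, with $C$ a model, $d\subseteq N$, and $P^C$ in place of $C_0$.
\end{proof}

\begin{obs}\label{bc}
For every model $L$ and tuple $z$ there is $L'=L[N]$ with $\tp(z/L')\in S_*(L')$. For any $*$-type $p$, if $a\models p|L$ then $a\models p|L'$.
\end{obs}

\begin{proof}
Take any model $K\supseteq Lz$, and take $L[P^K]$ inside $K$. Then use Lemma \ref{basic}(iv).
\end{proof}

\begin{lem}[Finite weight]\label{weight}
Let $p_n\in S_*(L)$ and $a_n\models p_n|La_{<n}$, for $n<\omega$. For every tuple $z$ we have $a_n\models p_n|Lz$ for all but finitely many $n$.
\end{lem}

\begin{proof}
The type of $(a_n)$ over $L$ is determined. So there are models $L=L_0\prec L_1\prec\cdots$ with $a_n\in L_{n+1}$ and $a_n\models p_n|L_n$. Apply Observation \ref{bc} to $\bigcup L_n$ and $z$, and let $\tp(z/L')$ be anchored at $b$.

For large $n$, the tuple $b$ is isolated over $L_n\cup P^{L'}$, so $a_n\models p_n|Lb$. Choose a model $C\supseteq Lb$ with $a_n\models p_n|C$. A formula $\chi(a_n,y)\wedge\neg d_{p_n}\chi(y)$, with $\chi$ over $L$, has no solution in $C$. So it does not hold of $z$.
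\end{proof}

\begin{obs}[Transfer]\label{transfer}
Let $p(x,x')$ and $r(z)$ be global $*$-types, where $x$ may be empty, and let $\psi(x,x',z)$ be a formula. Let $K$ be a model containing bases for $p,r$ and the parameters of $\psi$. Whether there are $aa'\models p|K$ and $z\models r|Ka$ satisfying $\psi$ depends only on the joint type of these bases and parameters, and not on $K$.
\end{obs}

\begin{proof}
By compactness, the condition says that for every $\chi(z,x,w)$ and all $w\in K$, the type $p$ contains $d_r\chi(x,w)\to\exists z(\chi\wedge\psi)$. As $p$ is definable, this is a set of first order sentences.
\end{proof}

\begin{de}
Let $p,r$ be global $*$-types.
\begin{enumerate}
\item They are \emph{weakly orthogonal over} a model $K$, containing bases for both, if $a\models p|K$ and $z\models r|K$ imply $a\models p|Kz$. We write $p\perp r$ if this holds for all such $K$, and $p\perp M$ if $p\perp r$ for all $r\in S_*(M)$.
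\item $p$ is \emph{foreign} to a formula $\varphi(y)$ if for all $\chi$ and $w$ it contains
\[ \forall y\,\big(\varphi(y)\to(\chi(x,y,w)\leftrightarrow d_p\chi(y,w))\big). \]
\item Let $M\prec_PK$. A type $p\in S_*(M)$ is \emph{minimal in $K$} if it is realized in $K\sm M$ and has least rank among such types. It is \emph{minimal} if it is minimal in some $K$.
\end{enumerate}
\end{de}

Foreignness is expressed by a partial type in the parameters. If $p$ is foreign to a formula $\varphi$ over $X$, and $a\models p|X$, then $a\models p|X\cup\varphi(\cC)$.

\begin{lem}\label{minimal}
Let $p\in S_*(M)$ be minimal in $K$, with special formula $\varphi(x,b)$. Let $b'\in M$ with $b'\equiv b$. Then either $p$ is foreign to $\varphi(x,b')$, or $\varphi(x,b')$ is special for some type that is minimal in $K$ and definable over every submodel of $M$ containing $b'$.
\end{lem}

\begin{proof}
If $\varphi(K,b')\subseteq M$, then the formulas expressing foreignness belong to $p$ for all $w\in M$, and hence for all $w$. Otherwise apply Lemma \ref{rank} to a solution in $K\sm M$.
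\end{proof}

\begin{lem}\label{orth}
Let $M_0\prec_1M$ and $\varphi(x,b)\in p\in S_*(M)$. If $p$ is foreign to $\varphi(x,b')$ for all $b'\equiv b$ in $M_0$, then $p\perp M_0$.
\end{lem}

\begin{proof}
Suppose $p\not\perp r$, where $r$ has a base $C\prec M_0$. This is witnessed by a formula $\psi(x,z,m)$ of the form $\chi\wedge\neg d_p\chi$. Let $B\prec M$ be a base of $p$ containing $Cb$. Choose $B_n\subseteq M_0$ with $B_n\equiv_{CB_{<n}}B$, and $m_n$ with $B_nm_n\equiv_CBm$. The copy $p_n$ of $p$ is foreign to $\varphi(x,b_l)$ for $l<n$.

Let $L$ be a model containing all the $B_nm_n$, and let $z\models r|L$. By Observation \ref{transfer} there are $a_n\models p_n|L$ with $\psi(a_n,z,m_n)$. By foreignness, $a_n\models p_n|La_{<n}$. This contradicts Lemma \ref{weight}.
\end{proof}

\begin{de}
A $*$-type is \emph{present} in $M$ if $M$ contains a base for it and an infinite Morley sequence in it over that base. A set $X$ \emph{dominates} $Y$ over $M$ if $z\models r|MX$ implies $z\models r|MXY$, for every $r$ present in $M$.
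\end{de}

If $M\prec_1K$ and $P^M=P^K$, then every type over $M$ realized in $K$ is present in $M$. Lemma \ref{weight} has the following consequence. If $r$ is present in $M$ with base $C$, then for each tuple $b$ there are $z'\in M$ and a model $C'\supseteq Cb$ with $z'\models r|C'$.

\begin{lem}\label{close}
Let $M_1\prec K$. Let $\mathcal P$ be a set of tuples of $K$ that realize $*$-types over $M_1$, closed under appending elements of $M_1$. Suppose that for $a\in\mathcal P$, each consistent $\varphi(y,a)$ has a solution $c$ with $ac\in\mathcal P$.

Then each $a\in\mathcal P$ begins an increasing sequence from $\mathcal P$, with union $D$, such that some model $M_2$ with $M_1\prec_PM_2\prec K$ is constructible over $M_1D$.
\end{lem}

\begin{proof}
By bookkeeping, arrange that $D$ and $D\cap M_1$ are countable models and that $\tp(D/M_1)$ is definable over $D\cap M_1$. Then $M_1\cup D$ is good.
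\end{proof}

\begin{lem}\label{dom}
\begin{enumerate}
\item If $M_0\prec_PM_1\prec_PK$ and $a\in K$, then $M_1a$ dominates, over $M_0$, some model $M_2\prec K$ containing $M_1a$.
\item Let $M_0\prec_PM_1$, and let $a\in M_1$ dominate $M_1$ over $M_0$. If $M_0\prec_1L$ and $M_1\ind_{M_0}L$, then $a$ dominates $M_1$ over $L$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) By Lemmas \ref{close} and \ref{basic}(iv), it is enough to show, for any $a\in K$, that a consistent $\varphi(y,a)$ has a solution in $K$ dominated by $M_1a$. Choose a solution $c$ with $\rho(\tp(ca/M_1))$ least. Let $\eta(y,x,b)$ be special for this type.

Suppose that $r$ is present in $M_0$, $z\models r|M_1a$, and $\models\psi(z,c,a,m)$, where $m\in M_1$ and $\psi$ is of the form $\chi\wedge\neg d_r\chi$. Choose $z'\in M_0$ realizing $r$ over a model $C'$ that contains $abm$. Then some $c'\in K$ satisfies
\[ \varphi(c',a)\wedge\eta(c',a,b)\wedge\psi(z',c',a,m). \]
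The formula $\psi(z',y,x,m)$ has no solution in $C'$. So $\tp(c'a/M_1)$ is not anchored at $b$, and therefore has smaller rank. This is a contradiction.

(ii) A failure is witnessed by some $a'\in M_1$, a type $r$ present in $L$, and a formula $\chi\wedge\neg d_r\chi$ over $L$. Copy the base of $r$, its Morley sequence and the parameters of the formula into $M_0$, over a base of $\tp(aa'/M_0)$. Observation \ref{transfer} then gives a failure over $M_0$.
\end{proof}

\begin{lem}[Minimal types have weight one]\label{one}
Let $p\in S_*(M_0)$ be minimal, $M_0\prec_1M$, and $r$ present in $M$. If $a\models p|M$ and $z\models r|Mz^*$, then $a\models p|Mz$ or $a\models p|Mz^*$.
\end{lem}

\begin{proof}
Suppose that both conclusions fail. Let $p$ be minimal in $K$, with special formula $\varphi(x,b)$.

By Observation \ref{bc}, there is a model $L\supseteq Mz^*$ with $z\models r|L$ and $\tp(az/L)\in S_*(L)$. Let $(a_iz_i)_{i<\omega}$ be a Morley sequence in this type. The $a_i$ all satisfy a fixed formula over $Mz^*$ that is not in $p$. So they do not form a Morley sequence in $p$. Let $k$ be least such that $a_{k+1}\not\models p|Ma_{\le k}z_{\le k}$.

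Put $d=(a_{<k},z_{\le k})$. The sequence is an indiscernible set, so $a_{k+1}\models p|Ma_{<k}z_{<k}$ and $z_k\models r|Ma_{<k}z_{<k}a_{k+1}$. By commutation, $a_{k+1}\models p|Md$. Hence $p$ contains a formula
\[ \exists y\,\big(\varphi(y,b)\wedge\psi_1(x,y,d)\wedge\psi_2(z_k,y)\big), \]
witnessed at $x=a_{k+1}$ by $y=a_k$. Here $\psi_1=\chi_1\wedge\neg d_p\chi_1$ and $\psi_2=\chi_2\wedge\neg d_r\chi_2$ are over $M$.

This is a first order condition on $d$ over $M$. Choose $z'\in M$ realizing $r$ over a model that contains $b$ and all the parameters involved. Extend $z'$ to a tuple $d'\in M$ satisfying the condition. Now copy $d'$ and the parameters into $M_0$, over a base of $p$ containing $b$.

A realization of $p$ in $K$ yields a witness $c\in K$ for the copied formula. The clause $\psi_1$ shows that $c\in K\sm M_0$. The clause $\psi_2$ shows that $\tp(c/M_0)$ is not anchored at $b$. Since $\varphi(c,b)$ holds, this contradicts the minimality of $p$.
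\end{proof}

\section{The dimensional order property}

\begin{de}\label{dop}
$T$ has the \emph{dimensional order property} (DOP) over $P$ if there are a non-algebraic $p\in S_*(M')$ and $\varphi(x,b)\in p$ such that one of the following holds.
\begin{itemize}
\item[(a)] $M'=M_1[N]$ with $P^{M_1}\prec_1N$, and $p$ is foreign to $\varphi(x,b')$ for every $b'\equiv b$ in $M_1$.
\item[(b)] $M'=M_1\oplus_{M_0}M_2$ with $M_0\prec_1M_1,M_2$, and $p$ is foreign to $\varphi(x,b')$ for every $b'\equiv b$ in $M_1$ or in $M_2$.
\end{itemize}
\end{de}

Clause (b) is a form of the classical property. Clause (a) says that enlarging $P$ creates a new dimension, as it does for a map onto $P$ with infinite fibres.

\begin{theorem}\label{dopthm}
If $T$ has DOP over $P$, then Theorem \ref{main}(B) holds.
\end{theorem}

\begin{proof}
In each case we find a countable set $G$ and a base $B\supseteq Gb$ of $p$ that is atomic over $G$. We also find copies $G_s$ of $G$, for $s\in\lambda^m$, with the following property.
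\begin{itemize}
\item[$(\dagger)$] If $s\ne s'$, and $B',B''$ are any copies of $B$ over $G_s,G_{s'}$, then $p'$ is foreign to $\varphi(x,b'')$ or $p''$ is foreign to $\varphi(x,b')$.
\end{itemize}

\emph{Case (a).} Here $m=1$. Take a countable $(B,C)\prec(M',M_1)$ such that $B$ contains $b$ and a base of $p$. Let $e$ enumerate $P^B$, and let $G=Ce$. Choose $e_l\subseteq P^{M_1}$ with $e_l\equiv_{Ce_{<l}}e$, for $l<\omega$.

Consider the statement that, for all copies $B'$ over $Ce'$ and $B''$ over $Ce''$, the type $p'$ is foreign to $\varphi(x,b'')$. Since $B$ is atomic over $Ce$, this is a partial type in $(e',e'')$ over $C$.

It holds of $(e,e_l)$. Indeed, a copy over $Ce_l$ can be moved into $M_1$ over $Cee_l$, since $Ce_l\subseteq_tC\cup P^\cC$. After that, a copy over $Ce$ can be moved to $B$ over $M_1N$. So the statement holds of $(e_{l'},e_l)$ whenever $l<l'$.

Compactness gives $(e_s)_{s<\lambda}$ such that the sets $G_s=Ce_s$ satisfy $(\dagger)$. Let $N^*\prec P^\cC$ have cardinality $\lambda$ and contain the $e_s$. Put $A=C\cup N^*$.

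\emph{Case (b).} Here $m=2$. Take a countable $(B,C_0,C_1,C_2)\prec(M',M_0,M_1,M_2)$ such that $B$ contains $b$ and a base of $p$. Let $G=C_1C_2$. Let $A$ be the union of copies $C_1^i,C_2^j$ $(i,j<\lambda)$, all independent over $C_0$, and put $G_{ij}=C_1^iC_2^j$.

By Lemma \ref{basic}(ii),(iv), the joint type of $B',B''$ in $(\dagger)$ depends only on which coordinates of $s,s'$ agree. Choose $C_1'C_2'\equiv_{C_0}C_1C_2$ in $M_0$. There are copies of $B$ over $C_1C_2'$ in $M_1$, over $C_1'C_2$ in $M_2$, and over $C_1'C_2'$ in $M_0$. This proves $(\dagger)$. Also $p\perp C_0$, by Lemmas \ref{rich} and \ref{orth}.

\medskip
Given $R\subseteq\lambda^m$, we now build a model $M_R$. Begin with a constructible model over $A$, and choose in it copies $B_s$ of $B$ over $G_s$. For each $s\in R$, perform the following $\aleph_1$ times. Adjoin a countable model that is locally atomic over $B_sa$, where $a\models p_s|B_s$, independently over $B_s$ from everything so far. Then pass to a constructible model over the union.

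Let $\Phi_s$ say: there is a copy $B'$ of $B$ over $G_s$ such that $p'|X$ is realized for every countable $X\supseteq B'$. If $s\in R$, then $M_R$ contains an uncountable Morley sequence in $p_s$, so $\Phi_s$ holds. By Lemma \ref{force}, it remains to refute $\Phi_s$ for $s\notin R$. Let $B'\subseteq M_R$ be a copy over $G_s$.

The model $M_R$ is built by a well-ordered sequence of steps. A step adjoins either an element isolated by a specified formula, or a countable tuple realizing a specified global $*$-type. In case (a) we start from $A$. In case (b) we start from $C_0$ and count the $C_1^i,C_2^j$ as the first steps. Choose a countable set of steps, closed under taking the parameters of these specifications, such that their union with a countable part of the starting set is a model $X\supseteq B'$.

Every other step still meets its specification when $X$ is added to its predecessors. To see this, add the later steps in $X$ one at a time. Suppose $D$ meets its specification over $Z$, and $D'$ meets its specification over $ZD$, with parameters in $Z$. If $D'$ is isolated, then $\tp(D/Z)\vdash\tp(D/ZD')$. If $D'$ is not, then $Z\subseteq_tZD'$, which suffices when $D$ is isolated. In the remaining case the two types commute.

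Let $z\models p'|X$. Then $z\models p'|XA$. In case (a) this is Lemma \ref{basic}(iv), and in case (b) it follows from $p'\perp C_0$. We claim that $z$ continues to realize $p'$ over the result of each remaining step. For an isolated element, use Lemma \ref{basic}(iv). For a model locally atomic over $B_{s'}a$, use $(\dagger)$ and commutation to add $a$, and then Lemma \ref{basic}(ii),(iv).

Thus $z\models p'|M_R$. As $p'$ is non-algebraic, $M_R$ omits $p'|X$.
\end{proof}

\section{Decomposition of models}

In this section we also assume that $T$ does not have DOP over $P$.

\begin{theorem}[Descent]\label{descent}
Every model $M$ is constructible over $M_1\cup P^M$ for some $M_1\prec M$ with $|P^{M_1}|\le\cc$.
\end{theorem}

\begin{proof}
Take $M_0\prec_1M$ of cardinality at most $\cc$, and a maximal $M_1$ with $M_0\prec_PM_1\prec M$. Take $M'=M_1[P^M]$ inside $M$. Then $M_1\prec_1M'$ by Lemma \ref{rich}.

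Let $\mathcal P$ be the set of tuples of $M$ whose types over $M'$ are definable over $M_1$. It satisfies the hypothesis of Lemma \ref{close}. Indeed, given $a\in\mathcal P$ and a consistent $\varphi(y,a)$, choose a solution $c\in M$ with $\rho(\tp(ca/M'))$ least, and a special formula $\eta(y,x,b)$. Choose $b'\in M_1$ with the same type as $b$ over a base of $\tp(a/M')$ in $M_1$. Then $\varphi(y,a)\wedge\eta(y,a,b')$ has a solution $c'\in M$. The type $\tp(c'a/M')$ is anchored at $b'$, so $ac'\in\mathcal P$.

By the maximality of $M_1$, every member of $\mathcal P$ lies in $M_1$. Suppose $M'\ne M$, and take a type over $M'$ that is minimal in $M$. By Lemma \ref{minimal}, it witnesses Definition \ref{dop}(a).
\end{proof}

\begin{theorem}\label{step}
Let $M_0\prec_1K$ with $P^{M_0}=P^K$. Then $K=\bigoplus_{M_0}K_i$, where each $K_i$ is dominated over $M_0$ by a tuple $a_i\in K_i$ whose type over $M_0$ is minimal in some submodel of $K$.
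\end{theorem}

\begin{proof}
Choose a maximal family $(a_i)$ of such tuples in $K$, independent over $M_0$. By Lemma \ref{dom}(i) and Zorn's lemma, choose maximal models $K_i\prec K$ containing $M_0a_i$ and dominated by $a_i$. All types over $M_0$ realized in $K$ are present in $M_0$, so the $K_i$ are independent. Take their sum $K'$ inside $K$, and suppose $K'\ne K$.

No $c\in K\sm K'$ satisfies $c\ind_{M_0}K'$. Otherwise a submodel dominated by $c$ would be independent from $K'$. A tuple of minimal type in it could then be added to the $a_i$.

Choose $p\in S_*(K')$ minimal in $K$, a special formula $\varphi(x,b)$, and a finite set $J$ such that $b$ is isolated over $M_0\cup\bigcup_{i\in J}K_i$. Do this so that $|J|$ is least.

Suppose $|J|\ge2$, and fix $i\in J$. Inside $K'$ there is a sum $K_i\oplus L$ containing $b$, where $L$ is a sum of the $K_j$ with $j\in J\sm\{i\}$. The type $p$ is definable over this sum. By Lemma \ref{minimal} and the choice of $J$, it is foreign to $\varphi(x,b')$ for all $b'\equiv b$ in $K_i$ or in $L$. This is Definition \ref{dop}(b).

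So $b$ lies in one $K_i$, and $p$ is definable over $K_i$. By the second paragraph and Lemmas \ref{minimal} and \ref{orth}, $p\perp M_0$. Hence, if $c\in K$ realizes $p$, then $a_i$ dominates $K_ic$ over $M_0$. Now Lemma \ref{dom}(i) contradicts the maximality of $K_i$.
\end{proof}

\begin{de}\label{deep}
A \emph{chain} is a finite or infinite sequence $M_0\prec_1M_1\prec_1\cdots$ of models of cardinality at most $\cc$ with the same $P$-part, together with tuples $a_n\in M_{n+1}$, such that:
\begin{enumerate}
\item $q_n=\tp(a_n/M_n)$ is minimal;
\item $a_n$ dominates every $M_k$ over $M_n$;
\item $q_{n+1}\perp M_n$.
\end{enumerate}
$T$ is \emph{deep} over $P$ if there is an infinite chain, and \emph{shallow} otherwise.
\end{de}

An \emph{independent tree} is an increasing family $(M_\eta)_{\eta\in J}$ of models with the same $P$-part, indexed by a tree of height at most $\omega$, such that
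\[ \textstyle\bigcup_{\eta\ge\mu}M_\eta\ \ind_{M_\nu}\ \bigcup_{\eta\not\ge\mu}M_\eta\qquad\text{whenever $\mu$ is a child of $\nu$.} \]
If $J$ is well-founded, we can form the \emph{iterated sum} by the recursion $K_\nu=\bigoplus_{M_\nu}K_\mu$, where $\mu$ ranges over the children of $\nu$. By Lemma \ref{basic}(ii), the result is constructible over $\bigcup M_\eta$.

\begin{theorem}\label{shallow}
If $T$ is shallow over $P$, then Theorem \ref{main}(A) holds.
\end{theorem}

\begin{proof}
Let $K$ be a model with $|P^K|\le\cc$. At the root put $K$, together with a $\prec_1$-submodel of cardinality at most $\cc$ containing $P^K$. Given $M_\nu\prec_1K_\nu$, write $K_\nu=\bigoplus_{M_\nu}K_\mu$ by Theorem \ref{step}, with $K_\mu$ dominated by $a_\mu$. Choose $M_\mu\prec_1K_\mu$ of cardinality at most $\cc$ containing $M_\nu a_\mu$, and continue.

Each branch is a chain. Only clause (iii) needs proof. No $c\in K_\mu\sm M_\mu$ satisfies $c\ind_{M_\nu}M_\mu$, because $a_\mu$ dominates $K_\mu$. So, by Lemmas \ref{minimal} and \ref{orth}, every type over $M_\mu$ that is minimal in a submodel of $K_\mu$ is orthogonal to $M_\nu$.

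The isomorphism types of finite chains form a well-founded tree of cardinality at most $2^\cc$. Let $\gamma_0<(2^\cc)^+$ be its rank. Then our tree has rank at most $\gamma_0$, and $K$ is its iterated sum. Together with Theorem \ref{descent} and Lemma \ref{basic}(ii), this gives the decomposition in (A).

Now we count models of cardinality at most $\aleph_\alpha$. Let $\theta=|\alpha|+2^\cc$. A sum over $M_\nu$ is determined by the number of summands of each isomorphism type over $M_\nu$. There are at most $\theta$ possible values for each number, and at most $\theta$ choices for $M_\mu$ over $M_\nu$. By induction on $\beta\le\gamma_0$, there are at most $\beth_{\beta+1}(\theta)$ iterated sums of rank at most $\beta$ over a given root.

Finally, the isomorphism type of $M_1[N]$ over $N$ is determined by the subset $P^{M_1}\subseteq N$ and the isomorphism type of $M_1$ over it. Thus
\[ I(\aleph_\alpha,N)\le|N|^\cc+\beth_{\gamma_0+1}(\theta), \]
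and $\gamma=2+\gamma_0+1$ is as required.
\end{proof}

\section{Deep theories and the main theorem}

\begin{theorem}\label{deepthm}
If $T$ is deep over $P$, then there is $N$ such that $I(\lambda,N)=2^\lambda$ for all $\lambda\ge\cc^{++}$.
\end{theorem}

\begin{proof}
Fix an infinite chain, and let $N$ be its $P$-part.

Let $J_\beta$ be the tree consisting of a root followed by $\cc^{++}$ copies of each $J_{\beta'}$ with $\beta'<\beta$. It has rank $\beta$. Let $J^*_\beta$ be a root followed by $\cc^+$ copies of $J_\beta$. For $X\subseteq\lambda$, let $J^X$ be a root followed by $\cc^{++}$ copies of each $J_\beta$ $(\beta<\lambda)$ and of each $J_\beta^*$ $(\beta\in X)$. Then $\beta\in X$ iff $J^X$ has a node of rank $\beta+1$ with exactly $\cc^+$ children.

For $J=J^X$, form an independent tree $(M_\eta)_{\eta\in J}$ whose branches are copies of initial segments of the chain. Let $\MM$ be its iterated sum. It has cardinality $\lambda$, and $M_\eta\prec_1\MM$ for all $\eta$ by Lemma \ref{rich}. If $\nu$ is not a leaf, the distinguished tuples $a_\mu\in M_\mu$ of its children realize a common type $q_\nu\in S_*(M_\nu)$.

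Suppose that $\MM$ is also the iterated sum of a tree $(M'_\eta)_{\eta\in J'}$, with $J'=J^{X'}$ and with data $a'_\mu,q'_\nu$. We show that $X=X'$. For nodes that are not leaves, write $\nu\sim\nu'$ if $q_\nu$ and $q'_{\nu'}$ are not weakly orthogonal over $\MM$.

\medskip
\emph{Claim 1. Let $\mu$ be a child of $\nu$ and not a leaf. If a $*$-type $r$ has a base $B\prec\MM$ with $M_\mu\ind_{M_\nu}B$, then $q_\mu\perp r$.}

Let $C\prec M_\mu$ be a base of $q_\mu$. Copy $B$ into $M_\nu$ over a base of $\tp(C/M_\nu)$. The copy has the same type over $C$ as $B$ has. Now use $q_\mu\perp M_\nu$.

In particular, the types $q_\nu$ are pairwise orthogonal, and so are the $q'_{\nu'}$. By Lemma \ref{one}, each node is therefore related by $\sim$ to at most one node of the other tree.

\medskip
Let $\mathcal H$ be an elementary submodel of a large $H(\chi)$ that contains all these objects, with $|\mathcal H|\in\{\cc,\cc^+\}$ and $|\mathcal H|\subseteq\mathcal H$. Put $L=\MM\cap\mathcal H$. For either tree, $L$ is atomic over the union of the models indexed in $\mathcal H$. Moreover, $\MM$ is atomic over the union of $L$ and the whole tree. If $\nu\in\mathcal H$ has a child $\mu\notin\mathcal H$, then the models from $\mu$ upwards are independent from $L$ over $M_\nu$, by Lemma \ref{basic}(iv). Fix such $\nu$ and $\mu$ in $J$.

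\medskip
\emph{Claim 2. $\nu\sim\nu'$ for some $\nu'$ that has a child outside $\mathcal H$.}

Suppose not. Starting from $L$, adjoin the $M'_{\mu'}$ with $\mu'\notin\mathcal H$, one at a time and parents first. After each one, pass to a constructible model inside $\MM$.

We check that $a_\mu$ realizes $q_\nu$ over each model $K$ in this sequence. Let $\mu'$ be the next node and $\nu'$ its parent. By Observation \ref{transfer}, $q_\nu$ and $q'_{\nu'}$ are weakly orthogonal over $K$. So $a_\mu\models q_\nu|Ka'_{\mu'}$. By Lemma \ref{dom}(ii), $a_\mu\models q_\nu|KM'_{\mu'}$. Lemma \ref{basic}(iv) finishes the step.

Hence the type of $a_\mu$ over $L\cup\bigcup M'_\eta$ is finitely satisfiable in $L$. It is also isolated, so $a_\mu\in L$. This is a contradiction.

\medskip
\emph{Claim 3. If $\mu\sim\mu'$, then $\nu\sim\nu'$ for some $\nu'<\mu'$.}

By Claim 1, $\mu'\notin\mathcal H$. Let $\mu''\le\mu'$ be the least node outside $\mathcal H$, and let $\nu'$ be its parent. Suppose $\nu\not\sim\nu'$. Then $a_\mu\ind_La'_{\mu''}$. The types over $L$ of tuples from $M_\mu$ and from $M'_{\mu'}$ are present in $L$. So two applications of Lemma \ref{dom}(ii) give $M_\mu\ind_LM'_{\mu'}$. Hence $M_\mu\ind_{M_\nu}M'_{\mu'}$, and $q_\mu\perp q'_{\mu'}$ by Claim 1. This is a contradiction.

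\medskip
The three claims also hold with the trees exchanged. Each node other than the root has $\cc^+$ siblings of the same rank. So if $|\mathcal H|=\cc$, we can find $\mu\notin\mathcal H$ of any rank that occurs among the children of $\nu$.

By Claim 2, $\sim$ is a bijection between the nodes of $J$ and of $J'$ that are not leaves. By Claim 3 and induction on rank, it preserves ranks. By Claim 2 with $|\mathcal H|=\cc^+$, it preserves the property of having more than $\cc^+$ children. Therefore $X=X'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Superstability, local smallness, DOP and deepness can all be tested on models of cardinality at most $\cc$. To see this, intersect a witness with an elementary submodel of $H(\chi)$ of cardinality $\cc$ that is closed under countable sequences. The same applies to the auxiliary notions. In particular, in the definition of $\rho$ it is enough to test types over countable models. So these properties are unaffected by $\mathrm{Add}(\kappa,\lambda)$ when $\kappa>\cc$.

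If $T$ is not superstable over $P$, apply Theorem \ref{unss} in the extension. If it is superstable but not locally small, apply Theorem \ref{otop}. Otherwise Hypothesis \ref{h3} holds. If $T$ has DOP, apply Theorem \ref{dopthm}. If it has no DOP and is deep, apply Theorem \ref{deepthm} in the extension. Each of these cases gives (B). In the remaining case, Theorem \ref{shallow} gives (A).
\end{proof}

\end{document}
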